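\documentclass{amsart}
\usepackage{amsmath,amssymb,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}{Question}

\newcommand\eps{\varepsilon}
\newcommand\RR{\mathbb R}
\newcommand\ZZ{\mathbb Z}
\newcommand\TT{\mathbb T}
\newcommand\cE{\mathcal E}
\newcommand\cM{\mathcal M}
\newcommand\cN{\mathcal N}
\newcommand\Per{\operatorname{Per}}
\newcommand\Fix{\operatorname{Fix}}
\newcommand\diam{\operatorname{diam}}
\newcommand\htop{h_{\operatorname{top}}}

\begin{document}

\title[An index formula for measures of maximal entropy]{An index formula for measures of maximal entropy of diffeomorphisms with a dominated splitting}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that measures of maximal entropy are counted by the action on homology. Suppose that a smooth diffeomorphism has an oriented dominated splitting which is the stable--unstable splitting of each of these measures. Then the exponential of the entropy is an eigenvalue in homology, and the number of ergodic measures of maximal entropy is, up to sign, the alternating sum of its multiplicities. For partially hyperbolic diffeomorphisms with one-dimensional center we prove a signed version, in which measures with opposite center exponents cancel.

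This gives a dichotomy for every $C^1$ partially hyperbolic diffeomorphism with one-dimensional center that is homotopic to the identity: either some ergodic measure of maximal entropy is nonhyperbolic, or both signs of the center exponent occur. It also gives uniqueness for derived from Anosov maps. No transitivity or integrability is assumed.
\end{abstract}

\maketitle

\section{Introduction}

The measure of maximal entropy of an Anosov diffeomorphism is a topological object. Ruelle and Sullivan \cite{RS} showed that, under an orientability assumption, its Margulis conditionals define a homology class which the map multiplies by the exponential of the entropy. The time-one map of an Anosov flow acts trivially on homology, and near it Buzzi, Fisher and Tahzibi \cite{BFT} found a different picture. On suitable open sets, either the maximizing measures are nonhyperbolic, or there are exactly two ergodic ones, with center exponents of opposite signs.

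We show that these two phenomena are governed by one formula. Measures of maximal entropy carry signs, as fixed points do, and their signed count can be read in homology.

Let $f$ be a diffeomorphism of a closed manifold $M$. An \emph{MME} is an ergodic invariant probability measure with entropy $\htop(f)$. Let $m_k(f)$ be the algebraic multiplicity, possibly zero, of $e^{\htop(f)}$ as an eigenvalue of $f_*$ on $H_k(M;\RR)$, and set
$$\iota(f):=\sum_k(-1)^k m_k(f).$$
If $f$ is partially hyperbolic with one-dimensional center, $\hat f$ denotes the map induced on the four-fold cover $\hat M$, possibly disconnected, of orientations of $E^u$ and $E^c$.

\begin{theorem}\label{thm-dichotomy}
Let $f$ be a partially hyperbolic $C^1$ diffeomorphism with one-dimensional center. If $\iota(\hat f)=0$, and in particular if $f$ is homotopic to the identity, then:
\begin{enumerate}
\item either some MME has zero center exponent,
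\item or there are two MMEs whose center exponents have opposite signs.
\end{enumerate}
Whenever neither (1) nor (2) holds, $\hat f$ has exactly $|\iota(\hat f)|$ MMEs, $\htop(f)$ is the logarithm of the spectral radius of $\hat f_*$, and the topological entropy is constant on a $C^1$ neighborhood of $f$.
\end{theorem}

When both signs occur, we can still count. Let $h^u,h^s$ be the entropies along the strong foliations, and let $N^-,N^+$ be the numbers of MMEs with negative and with positive center exponent.

\begin{theorem}\label{thm-index}
Let $f$ be a partially hyperbolic $C^2$ diffeomorphism with one-dimensional center, preserving orientations of $E^u$ and $E^c$. Assume that no ergodic measure satisfies $h^u(\mu)=h^s(\mu)=\htop(f)$. Then the MMEs are hyperbolic and finite in number, and
$$N^--N^+=(-1)^{\dim E^u}\iota(f).$$
\end{theorem}

Our third result, Theorem~\ref{thm-dominated}, needs no uniformly hyperbolic subbundle. It extends the theorem of Ruelle and Sullivan, with an exact count of the MMEs, to every $C^\infty$ diffeomorphism whose MMEs share a dominated hyperbolic splitting.

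\subsection*{Related results}
The MMEs of partially hyperbolic maps with one-dimensional center have been counted class by class. Derived from Anosov maps have one \cite{Ures,FPS}. Accessible maps with compact center leaves have a nonhyperbolic one or have both signs \cite{RHRHTU}. Flow-type maps with minimal strong foliations are treated in \cite{BFT} and by Crovisier and Poletti \cite{CP}. These proofs use a semiconjugacy or the geometry of a center foliation. In particular, the second measure is produced by sliding the first one along center leaves.

Without such a model, finiteness is known when the exponents of the relevant measures stay away from zero, by Mongez, Pacifico and Poletti \cite{MP,MPP} and by Buzzi, Crovisier and Sarig \cite{SPR}. These works do not determine the number. The finiteness in our theorems is therefore not new for $C^2$ maps; the count is.

The link between entropy and homology goes back to \cite{RS,SW} for uniformly hyperbolic maps. Hua, Saghin and Xia \cite{HSX} use it for partially hyperbolic maps, assuming that the strong foliations carry nontrivial homology. Here nontriviality in homology is a conclusion.

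\subsection*{Strategy of proof}
We compute the growth of the Lefschetz numbers $L(f^n)$ in two ways.

First, each hyperbolic MME accounts for exactly $e^{n\htop(f)}$ hyperbolic points of period $n$, in the sense of Abel means. The constant $1$ is the point of the argument. We get it by cutting a long orbit at marked return times and comparing the number of markings with the number of resulting lists of closed loops.

Second, the other periodic points may be degenerate or extremely numerous, but their total index is exponentially smaller. For a general dominated splitting we bound it by a small random perturbation and the area formula. For a one-dimensional center we cancel them in pairs along center curves.

\subsection*{The use of periodic points}
Our shadowing lemma is a version of the lemma of Liao and Gan \cite{Liao,Gan} and uses their rescaling idea. Closing typical orbits is Katok's method \cite{Katok}. Sharp lower bounds for periodic points were obtained from symbolic dynamics by Buzzi \cite{Buzzi}, and a prime orbit theorem on surfaces by Liao and Tong \cite{LT}. We use no coding, which is why $C^1$ regularity is enough.

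\subsection*{Comments}
Question~5 of \cite{BFT} asks whether the entropy of flow-type maps has a homological interpretation. Our results say what homology does detect: the imbalance between the two signs. For $C^2$ maps, Theorem~\ref{thm-dichotomy} and \eqref{eq-LY} below also show that, if $\iota(\hat f)=0$, both $h^u$ and $h^s$ attain the value $\htop(f)$. Corollary~\ref{cor-torus} answers Question~1 of \cite{MPP} for $C^2$ maps.

In one respect Theorem~\ref{thm-dichotomy} says less than \cite{BFT}: it does not prevent hyperbolic and nonhyperbolic MMEs from coexisting. In our generality they can, as products of an Anosov map with a circle map show. The hypothesis of Theorem~\ref{thm-index} holds, for instance, for the accessible discretized Anosov flows with minimal strong foliations that are not time-one maps of topological flows \cite{CP}.

\subsection*{Questions}
Our estimates on orbit segments rely on domination.

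\begin{question}
Is there an index formula for $C^\infty$ surface diffeomorphisms, counting the MMEs whose unstable bundle has an invariant measurable orientation?
\end{question}

\begin{question}
In Theorem~\ref{thm-index}, are the MMEs the generators of a chain complex computing the generalized eigenspaces of $e^{\htop(f)}$, as in Morse theory?
\end{question}

\section{Background}

Throughout, $M$ is closed but not necessarily connected, $d=\dim M$ and $h=\htop(f)$. Birkhoff sums are written $S_n$, Bowen balls $B_n(x,\rho)$, and empirical measures $\delta^n_x=\frac1n\sum_{0\le j<n}\delta_{f^jx}$.

\subsection{Dominated splittings}
An invariant splitting $TM=E\oplus F$ is \emph{dominated} if, for some $q\geq1$ and all $x$, we have $\|Df^q|E_x\|\,\|(Df^q|F_x)^{-1}\|<1$. The map is \emph{partially hyperbolic} if it has a dominated splitting $E^s\oplus E^c\oplus E^u$ into nontrivial bundles, with $E^s$ uniformly contracted and $E^u$ uniformly expanded. We then use an adapted metric \cite{Gou}. If $\dim E^c=1$, we set $\varphi=\log\|Df|E^c\|$. The center exponent is $\lambda^c(\mu)=\int\varphi\,d\mu$.

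We call $f$ \emph{regular} if one of the following holds:
\begin{enumerate}
\item[(R1)] $f$ is $C^\infty$;
\item[(R2)] $f$ is $C^1$ and partially hyperbolic, and $E^c$ is a dominated sum $E_1\oplus\dots\oplus E_k$ of line bundles.
\end{enumerate}

\subsection{Entropy and volume}
Let $\|\Lambda A\|$ be the largest norm of an exterior power of the linear map $A$, the power $0$ included.

\begin{lemma}\label{lem-regular}
Let $f$ be regular.
\begin{enumerate}[(a)]
\item The entropy is upper semicontinuous on invariant measures. Hence MMEs exist.
\item Let $\cN$ be a neighborhood of the set of invariant measures with entropy $h$. There is $\delta>0$ such that, for every $\rho>0$ and all large $n$, any $(n,\rho)$-separated set of points $x$ with $\delta_x^n\notin\cN$ has at most $e^{n(h-\delta)}$ elements.
\item For each $\eps>0$ there is $\rho>0$ such that $\int_{B_n(x,\rho)}\|\Lambda Df^n\|\le e^{\eps n}$ for all $x$ and all large $n$.
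\end{enumerate}
\end{lemma}

\begin{proof}
Item (a) is due to Newhouse \cite{New} in case (R1), and follows from entropy expansiveness \cite{DFPV,LVY} in case (R2).

For (b), cover the complement of $\cN$ by finitely many compact convex sets containing no invariant measure of entropy $h$. By (a), invariant measures in these sets have entropy at most $h-2\delta$, for some $\delta>0$. Misiurewicz's construction \cite[Theorem 8.6]{Walters} turns separated sets with empirical measures in one of these convex sets into an invariant measure in the same set, whose entropy is at least their growth rate.

In case (R1), item (c) is Yomdin's bound on local volume growth \cite{Yomdin}, applied to $\mathrm{id}\times f$ and the diagonal of $M\times M$. In case (R2), $\|\Lambda Df^n\|\le C\max_j|\det Df^n|F_j|$, where $F_j=E_j\oplus\dots\oplus E_k\oplus E^u$ and $1\le j\le k+1$. Slice $B_n(x,\rho)$ by flat discs tangent to a thin cone around $F_j$. For small $\rho$, the chord joining two points of a slice stays in the cone up to time $n$. So $f^n$ maps the slice to a graph of bounded volume. Its Jacobian along the slice is at least a constant times $|\det Df^n|F_j|$. Fubini's theorem concludes.
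\end{proof}

\subsection{Entropy along the strong foliations}\label{s-unstable}
For a partially hyperbolic $f$, the function $h^u$ is affine, upper semicontinuous and bounded by the entropy \cite{HHW}. Hence $h^u(\mu)$ is the average of its values on the ergodic components of $\mu$. If $f$ is $C^2$, $\dim E^c=1$ and $\mu$ is ergodic, then by Ledrappier and Young \cite{LY}:
\begin{equation}\label{eq-LY}
\lambda^c(\mu)\le0\implies h^u(\mu)=h(\mu),\qquad \lambda^c(\mu)\ge0\implies h^s(\mu)=h(\mu).
\end{equation}
We also use the variational principle for unstable pressure \cite{HWZ}. Let $\psi$ be continuous and let $W$ be a compact strong unstable disc. The exponential growth rate of $\sum_{y\in Y}e^{S_n\psi(y)}$, over $(n,\rho)$-separated sets $Y\subset W$, is at most $\sup_\mu\big(h^u(\mu)+\int\psi\,d\mu\big)$.

\subsection{Lefschetz numbers}
Recall that $L(g)=\sum_k(-1)^k\operatorname{tr}(g_*|H_k(M;\RR))$. When the fixed points of $g$ are nondegenerate, $L(g)$ is the sum of their indices $\operatorname{sign}\det(I-Dg)$. For a sequence $c_n=O(e^{nh})$ we write, when the limit exists,
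$$\operatorname{Ab}(c_n):=\lim_{z\uparrow e^{-h}}(1-ze^h)\sum_{n\ge1}c_nz^n .$$
The series $\sum L(f^n)z^n$ represents the alternating sum of the functions $z\lambda/(1-z\lambda)$ over the eigenvalues $\lambda$ of $f_*$. Therefore
\begin{equation}\label{eq-abel}
L(f^n)=O(e^{nh})\implies \operatorname{Ab}(L(f^n))=\iota(f).
\end{equation}

\section{Main Results}

We begin with the case of a single index.

\begin{theorem}\label{thm-dominated}
Let $f$ be a regular diffeomorphism with a dominated splitting $TM=E\oplus F$, preserving an orientation of $F$. Assume that every MME has only negative exponents along $E$ and only positive exponents along $F$. Then the number of MMEs is exactly $(-1)^{\dim F}\iota(f)$. In particular, $e^{\htop(f)}$ is an eigenvalue of $f_*$.
\end{theorem}

Without the orientation assumption, the theorem applies to the double cover that orients $F$. The number of MMEs of $f$ is then at most the sum of the Betti numbers of this cover.

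\begin{corollary}\label{cor-torus}
Let $f$ be a diffeomorphism of $\TT^d$ homotopic to a hyperbolic automorphism $A$ and satisfying the assumptions of Theorem~\ref{thm-dominated}, except perhaps the one on orientation. Then $f$ has a unique MME, and $\htop(f)=\htop(A)$.

This applies if $f$ is $C^2$, has a dominated splitting $E^s\oplus E_1\oplus E_2\oplus E^u$ as in {\rm(R2)}, and $h^u(\mu),h^s(\mu)<\htop(f)$ for every invariant $\mu$.
\end{corollary}

In \cite{MPP}, the last condition is verified for the maps of $\TT^4$ that are joined to their linear part by a path of partially hyperbolic maps. That paper proves finiteness and asks about uniqueness.

\begin{corollary}\label{cor-minimal}
Let $f$ be a partially hyperbolic $C^2$ diffeomorphism with one-dimensional center and minimal strong foliations.
\begin{enumerate}[(a)]
\item If $\iota(\hat f)=0$, then either some MME is nonhyperbolic, or there are exactly two MMEs and their center exponents have opposite signs.
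\item Under the assumptions of Theorem~\ref{thm-index}, there is exactly one MME if $\iota(f)\ne0$, and there are exactly two if $\iota(f)=0$.
\end{enumerate}
\end{corollary}

All these results rest on one counting statement. Let $f$ be $C^1$. Let $E\oplus F$ be a continuous invariant splitting, with continuous norms on $E$ and $F$ such that the functions
$$a(x)=\log\|Df|E_x\|,\qquad b(x)=\log\|(Df|F_x)^{-1}\|$$
satisfy $a+b\le-2\gamma$ for some $\gamma>0$. An ergodic measure is \emph{adapted} if $a$ and $b$ both have negative integral. Let $\cE$ be the set of adapted MMEs. Let $\cM$ be the set of invariant measures with almost all ergodic components in $\cE$. We consider the condition:
\begin{enumerate}
\item[(T)] every limit of a sequence of adapted ergodic measures whose entropies tend to $h$ belongs to $\cM$.
\end{enumerate}
For $\chi>0$, set
$$\Per_\chi(n)=\{p\in\Fix(f^n):\ S_na(p)\le-\chi n,\ S_nb(p)\le-\chi n\}.$$

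\begin{proposition}\label{prop-count}
Under {\rm(T)}, the set $\cE$ is finite and, for every small $\chi>0$,
$$\#\Per_\chi(n)=O(e^{nh})\quad\text{and}\quad\operatorname{Ab}(\#\Per_\chi(n))=\#\cE.$$
\end{proposition}

It is proved in Section~\ref{s-count}. Section~\ref{s-lefschetz} compares $\#\Per_\chi(n)$ with $L(f^n)$, and Section~\ref{s-final} deduces the theorems.

\section{Counting hyperbolic periodic points}\label{s-count}

We assume (T). Then the closure of $\cE$ lies in $\cM$. So $\cM$ is the set of barycenters of probability measures on this closure, and it is compact. We fix $\chi>0$ such that $3\chi\le\gamma$ and such that $a$ and $b$ have integral at most $-4\chi$ for every measure in $\cM$. Everything below also applies to any smaller value of $\chi$.

\subsection{Shadowing}
Let $0<\kappa\le\gamma$, and let $(x_j)_{j\in\ZZ}$ be any sequence in $M$. For $t\in\ZZ$ put
$$\sigma_t(j)=\sum_{t\le i<j}(a(x_i)+\kappa)\quad(j\ge t),\qquad \sigma_t(j)=\sum_{j\le i<t}(b(x_i)+\kappa)\quad(j\le t).$$
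The \emph{$\kappa$-defect} at time $t$ is $D_t=\sup_j\sigma_t(j)\ge0$. The defect of a point is that of its orbit at time $0$.

An $n$-periodic sequence is \emph{$\kappa$-hyperbolic} if $\sigma_0(n)\le0$ and $\sigma_0(-n)\le0$. Its defects are then finite, and
$$W_t(j)=\sup\{e^{\sigma_{t'}(j)}:\ t'\equiv t \bmod n\}$$
is an $n$-periodic function of $j$ with $W_t(t)\ge1$ and $W_t\le e^{D_t}$.

\begin{lemma}\label{lem-shadow}
Given $\kappa$, there are $\rho>0$ and $L\geq1$ with the following property. Let $(x_j)$ be $n$-periodic and $\kappa$-hyperbolic. Let $(g_j)$ be an $n$-periodic sequence of diffeomorphisms $\rho$-close to $f$ in the $C^1$ topology. Set
$$e_t=d(g_{t-1}(x_{t-1}),x_t),\qquad w_j=\max_te_tW_t(j),\qquad w=\max_jw_j,$$
and assume $Lw\le\rho$. Then:
\begin{enumerate}[(a)]
\item There is exactly one $n$-periodic sequence with $y_{j+1}=g_j(y_j)$ and $d(y_j,x_j)\le\rho$ for all $j$. It satisfies $d(y_j,x_j)\le Lw_j$.
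\item The point $y_0$ is a nondegenerate fixed point of $g_{n-1}\circ\dots\circ g_0$. If $Df$ preserves an orientation of $F$, its index is $(-1)^{\dim F}$.
\item Let $\theta>0$. There are $m$ and $w^*>0$, depending only on $f,\kappa,\theta$, such that the following holds if all $g_j=f$, $w\le w^*$, and $e_i=0$ for $0<|i-t|\le m$. The $F$-component of $\exp_{x_t}^{-1}y_t$ and the $E$-component of $\exp^{-1}_{f(x_{t-1})}y_t$ have norm at most $\theta w$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $a+b\le-2\kappa$, each function $e^{\sigma_t}$ satisfies the inequalities
\begin{equation}\label{eq-weights}
e^{a(x_j)+\kappa}\,w_j\le w_{j+1},\qquad e^{b(x_j)+\kappa}\,w_{j+1}\le w_j .
\end{equation}
They are preserved by suprema and positive multiples, so our weights $w_j$ satisfy them. We may assume the weights positive, by adding a multiple of $W_0$ that we then let tend to zero.

In the exponential charts at $x_j$ and $x_{j+1}$, write $g_j=A_j+N_j$. Here $A_j$ is linear and respects the splitting, with
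$$\|A_j|E\|\le e^{a(x_j)+\kappa/2},\qquad \|(A_j|F)^{-1}\|\le e^{b(x_j)+\kappa/2}.$$
The map $N_j$ satisfies $|N_j(0)|\le Ce_{j+1}$, and its Lipschitz constant on the ball of radius $\rho$ tends to $0$ with $\rho$. Extend $N_j$ to the whole tangent space by radial retraction.

Measure vectors at time $j$ by $|v|/w_j$. By \eqref{eq-weights}, $A_j|E$ and $(A_j|F)^{-1}$ then contract by $e^{-\kappa/2}$, and the ratios $w_j/w_{j+1}$ are bounded. So the periodic equation $v_{j+1}-A_jv_j=u_{j+1}$ has a unique solution. Its $E$-component at time $j$ is a sum over the $u_i$ with $i\le j$, and its $F$-component is a sum over the $u_i$ with $i>j$. The coefficients have rescaled norm at most $e^{-\kappa|i-j|/2}$. For small $\rho$, the equation with $u_{j+1}=N_j(v_j)$ is therefore a fixed point problem for a contraction. Since $e_j\le w_j$, this gives (a).

The same estimate shows that no product of the matrices $A_j+\tau DN_j$ over a period, $0\le\tau\le1$, has eigenvalue $1$. So the index is that of $A_{n-1}\cdots A_0$, which contracts $E$ and expands $F$. This gives (b).

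For (c), take $A_j=Df$ whenever $e_{j+1}=0$. The $F$-component of $v_t$ involves only the terms $u_i$ with $i>t$. For $i\le t+m$, the ratio $|u_i|/w_i$ tends to $0$ with $w$, because $f$ is $C^1$. The other terms contribute $O(e^{-\kappa m/2})\,w_t$. The same argument applies to the $E$-component of $v_{t-1}$, and we then apply $f$.
\end{proof}

We fix $\rho$ and $L$ valid for $\kappa\in\{\chi/2,\chi,2\chi\}$. By uniqueness, \emph{distinct points of $\Per_{\chi/2}(n)$ are $(n,\rho)$-separated}.

\begin{lemma}\label{lem-pliss}
Every $\kappa$-hyperbolic periodic sequence has a time with zero defect.
\end{lemma}

\begin{proof}
Since the sum of $b+\kappa$ over a period is nonpositive, there is $s$ with $\sigma_s(j)\le0$ for all $j\le s$. Choose $t\ge s$ maximizing $\sigma_s$ on $[s,\infty)$. Then $\sigma_t(j)\le0$ for $j\ge t$. For $s\le j\le t$, the sum of $a+\kappa$ over $[j,t)$ is nonnegative, so that of $b+\kappa$ is nonpositive. For $j<s$, we have $\sigma_t(j)=\sigma_t(s)+\sigma_s(j)\le0$.
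\end{proof}

\subsection{Concentration near the MMEs}

\begin{lemma}\label{lem-tight}
For each $\eps>0$ there are $D$ and a neighborhood $\cN$ of $\cM$ such that the following holds for large $n$. If $\delta_x^n\in\cN$, the periodic sequence repeating $x,\dots,f^{n-1}x$ is $3\chi$-hyperbolic. Its $\chi$-defects are all at most $\eps n$, and they are at most $D$ at all but $\eps n$ times in a period.
\end{lemma}

\begin{proof}
The first claim follows from the choice of $\chi$. Fix $\nu\in\cM$ and $\eta>0$. By the ergodic theorem, there is $\ell$ such that $u=(\ell^{-1}S_\ell a+2\chi)^+$ has $\nu$-integral less than $\eta$. Let $u_j$ be the corresponding quantities along the periodic sequence. If $\delta_x^n$ is close to $\nu$ and $n$ is large, their mean is less than $2\eta$. For any interval $I$ of times,
$$\sum_{j\in I}(a(x_j)+\chi)\le\sum_{j\in I}u_j-\chi|I|+C\ell .$$
Removing full periods from $I$ does not decrease the left side, so it is at most $2\eta n+C\ell$. By the maximal inequality, it is at most $C\ell$ for all $I$ starting at $t$, except for a proportion $2\eta/\chi$ of the times $t$. Argue likewise for $b$, and cover $\cM$ by finitely many of these neighborhoods.
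\end{proof}

\begin{lemma}\label{lem-concentration}
For each neighborhood $\cN$ of $\cM$ there is $\delta>0$ such that, for large $n$, at most $e^{n(h-\delta)}$ points $p\in\Per_\chi(n)$ have $\delta_p^n\notin\cN$. Moreover, $\#\Per_\chi(n)=O(e^{nh})$.
\end{lemma}

\begin{proof}
Let $P\subset\Per_\chi(n)$ have diameter $r\le\rho e^{-D}/4L$ and consist of points with $\chi$-defect at most $D$. Any periodic concatenation of their orbits has defect at most $D$ at the junctions. By Lemma~\ref{lem-shadow}, it is shadowed within $Le^Dr$. Different words of length $k$ give $(kn,\rho/2)$-separated points. So the closure $K$ of the shadowing orbits satisfies
\begin{equation}\label{eq-horseshoe}
h\ge\htop(f|K)\ge\tfrac1n\log\#P.
\end{equation}
As $r\to0$, the invariant measures on $K$ approach the convex hull of the measures $\delta_p^n$, $p\in P$.

Suppose the first claim fails. Then there is a compact convex set $\mathcal C$ disjoint from $\cM$ such that $e^{n(h-o(1))}$ points of $\Per_\chi(n)$ have $\delta^n_p\in\mathcal C$, along a subsequence of $n$. By Lemma~\ref{lem-pliss}, we may keep only points with zero defect, losing a factor $n$. We may also keep only those in a ball of radius $r$, with $r\to0$ slowly. The variational principle on $K$ gives adapted ergodic measures with entropy tending to $h$ that accumulate on $\mathcal C$. This contradicts (T).

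Now take $D$ and $\cN$ from Lemma~\ref{lem-tight} with $\eps=1/2$. Among the points of $\Per_\chi(n)$ with $\delta^n_p\in\cN$, at least half have defect at most $D$. Cover $M$ by sets of diameter $r$. By \eqref{eq-horseshoe}, there are $O(e^{nh})$ such points.
\end{proof}

\subsection{Boxes}
To get the exact constant, closing an orbit must not move it out of a box.

\begin{lemma}\label{lem-box}
Let $\omega$ be a finite measure on $M$, and let $\eps,D>0$. There are $n_0$ and finitely many disjoint compact sets $Q$ of arbitrarily small diameter, with open subsets $Q'\subset Q$, such that $\omega(M\setminus\bigcup Q')<\eps$ and the following holds.

Let $\kappa\in\{\chi,2\chi\}$. Consider a $\kappa$-hyperbolic periodic sequence made of orbit segments $x,\dots,f^{n-1}x$ with $n\ge n_0$ and $x,f^nx\in Q'$, for one fixed $Q$. Assume that its defects at the junctions are at most $D$. Then its shadowing orbit lies in $Q$ at each junction.
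\end{lemma}

\begin{proof}
Choose $\theta_0$ much smaller than $\eps/\omega(M)$, then $\theta$ much smaller than $\theta_0e^{-D}/L$. Cover all but $\eps/2$ of the mass by finitely many disjoint compact sets. Take each one inside a chart, of bounded distortion, in which $E$ and $F$ are $\theta$-close to the factors of $\RR^{\dim E}\times\RR^{\dim F}$. Cut the charts by grids of very small mesh $s$. For each cell meeting the compact set, let $Q$ and $Q'$ be the concentric closed and open cubes of sides $(1-\theta_0)s$ and $(1-2\theta_0)s$. Averaging over translations of the grids, we can ensure that $\bigcup Q'$ misses less than $\eps$ of the mass.

For a sequence as in the statement, $w=O(e^Ds)$. Let $t$ be a junction. If $s$ is small and $n_0$ is large, Lemma~\ref{lem-shadow}(c) shows that the second coordinate of $y_t$ differs from that of $x_t$ by $O(\theta Le^Ds)$. Likewise, its first coordinate differs from that of $f(x_{t-1})$ by $O(\theta Le^Ds)$. Both points lie in the product set $Q'$, so $y_t\in Q$.
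\end{proof}

We always take the boxes so small that the shadowing distance $Le^D\diam Q$ is less than $\rho/4$, and that $a$ and $b$ vary by less than $\chi/2$ at this scale.

\subsection{The count}

\begin{proof}[Proof of Proposition~\ref{prop-count}]
The bound $O(e^{nh})$ is in Lemma~\ref{lem-concentration}. For $0<z<e^{-h}$, write $u=ze^h$ and $T=1/(1-u)$.

\medskip\noindent\textbf{Step 1: Lower bound.}
Let $\mu_1,\dots,\mu_r$ be distinct elements of $\cE$, and let $\eps>0$. By the ergodic theorem, almost every point has finite $3\chi$-defect. Choose $D$ and disjoint compact sets $K_i$, with $\mu_i(K_i)>1-\eps$, on which this defect is at most $D$. Take boxes for $\omega=\sum\mu_i$, so small that each meets at most one $K_i$. We may assume $n_0\ge D/\chi$.

Fix $Q$ and $i$ such that $A=K_i\cap Q'$ has measure $\alpha=\mu_i(A)>0$. Set
$$B(z)=\sum_n z^n\,\#(\Per_\chi(n)\cap Q).$$
We claim that
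\begin{equation}\label{eq-lower}
\liminf_{z\uparrow e^{-h}}(1-u)B(z)\ge\alpha.
\end{equation}

Suppose $x,f^nx\in A$ with $n\ge n_0$. The sequence repeating this segment is $2\chi$-hyperbolic. Lemmas~\ref{lem-shadow} and~\ref{lem-box} give a point $p\in\Per_\chi(n)\cap Q$, which we call the \emph{closing} of the segment. It satisfies
\begin{equation}\label{eq-closing}
d(f^jp,f^jx)\le L\,\diam(Q)\,e^{D-\chi\min(j,n-j)}\qquad(0\le j<n).
\end{equation}

Fix $z$ close to $e^{-h}$ and $\eta>0$. Let $k$ be large and $N=\lfloor kT\rfloor$. Consider the points $x\in A$ that visit $A$ at least $(\alpha-\eta)N+2$ times up to time $N$, the last time $t$ being at least $(1-\eta)N$. For large $N$ they form a set of measure at least $\alpha/2$.

By Katok's entropy formula \cite[Theorem 1.1]{Katok}, there is $\rho'>0$, independent of $N$, such that this set contains $e^{(1-\eta)N(h-\eta)}$ points that are $(\lfloor(1-\eta)N\rfloor,\rho')$-separated. We keep those with the most frequent value of $t$. By \eqref{eq-closing}, two segments of length $t$ with the same closing are $\rho'$-close, except within a bounded time of their ends. So only boundedly many of our points share a closing. We obtain a set $X$ of at least $e^{N(h-C\eta)}$ points whose segments of length $t$ have distinct closings.

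For $x\in X$, mark times $0=t_0<t_1<\dots<t_k=t$ at which $x$ visits $A$, with gaps at least $n_0$. This can be done in at least
$$\binom{\lfloor(\alpha-\eta)N\rfloor-kn_0}{k-1}$$
ways. Closing the $k$ pieces gives a list of $k$ points of $Q$, each in some $\Per_\chi(n)$, together with their periods $n=t_j-t_{j-1}$.

This list determines the marks. It also determines $x$. Indeed, two points of $X$ with the same list have closings of length $t$ that are $(t,\rho)$-close, hence equal. Since $z^t\ge z^N$,
$$B(z)^k\ge u^Ne^{-C\eta N}\binom{\lfloor(\alpha-\eta)N\rfloor-kn_0}{k-1}.$$
Take $k$-th roots, use $\binom{V}{k-1}\ge(V-k)^{k-1}/(k-1)!$, and let $k\to\infty$, then $\eta\to0$. We get
$$B(z)\ge e\,u^T(\alpha T-n_0-1).$$
As $u\to1$, we have $u^T\to e^{-1}$. This proves \eqref{eq-lower}.

Summing over the disjoint boxes and letting $\eps\to0$ gives
$$\liminf_{z\uparrow e^{-h}}(1-u)\sum_nz^n\#\Per_\chi(n)\ge r.$$
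The left side is finite by Lemma~\ref{lem-concentration}. So $\cE$ is finite, and we may take $r=\#\cE$.

\medskip\noindent\textbf{Step 2: Upper bound.}
Let $\eps>0$. Take $D$ from Lemma~\ref{lem-tight}, and boxes for $\omega=\sum_{\mu\in\cE}\mu$. For one box $Q$, let $P_n$ be the set of points of $\Per_\chi(n)\cap Q'$ with $\chi$-defect at most $D$, and put
$$B'(z)=\sum_{n\ge n_0}z^n\#P_n .$$
We claim that
\begin{equation}\label{eq-upper}
\limsup_{z\uparrow e^{-h}}(1-u)B'(z)\le\omega(Q).
\end{equation}

Consider a list of $k$ loops from the sets $P_n$, $n\geq n_0$, with total length $N$. Their concatenation is shadowed by a point $y\in\Per_{\chi/2}(N)$, which lies in $Q$ at each junction. By separation, $y$ and the junction times determine the list. If $V(y)$ is the number of visits of $y$ to $Q$ during the $N$ steps, then
$$B'(z)^k\le\sum_{N\ge k}z^N\sum_{y\in\Per_{\chi/2}(N)}\binom{V(y)}{k-1}.$$
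Let $\beta>\omega(Q)$. Since $Q$ is closed, $\nu(Q)<\beta$ for all $\nu$ in a neighborhood of $\cM$. Apply Lemma~\ref{lem-concentration} with $\chi/2$. For large $N$ there are at most $Ce^{Nh}$ points $y$, and all but $e^{N(h-\delta)}$ of them have $V(y)\le\beta N$. We use
$$\binom{V}{k-1}\le\Big(\frac VN\Big)^{k-1}\binom{N+k-1}{k-1},\qquad\sum_{N\ge0}u^N\binom{N+k-1}{k-1}=(1-u)^{-k}.$$
For large $k$, these give
$$B'(z)^k\le C\beta^{k-1}(1-u)^{-k}+(1-e^{-\delta})^{-k}.$$
Letting $k\to\infty$ yields $B'(z)\le\max\big(\beta/(1-u),\,1/(1-e^{-\delta})\big)$. This proves \eqref{eq-upper}.

The open set $\bigcup Q'$ has measure greater than $1-\eps$ for every measure close to $\cM$. By Lemma~\ref{lem-tight}, a periodic orbit in $\Per_\chi(n)$ whose measure is close to $\cM$ therefore spends a proportion at least $1-2\eps$ of its time in the sets $P_n$ of the various boxes. The other orbits are negligible by Lemma~\ref{lem-concentration}. Hence
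$$(1-2\eps)\limsup_{z\uparrow e^{-h}}(1-u)\sum_nz^n\#\Per_\chi(n)\le\sum_Q\omega(Q)\le\#\cE .$$
Letting $\eps\to0$ finishes the proof.
\end{proof}

\section{Comparison with the Lefschetz numbers}\label{s-lefschetz}

\subsection{A single index}

\begin{proposition}\label{prop-single}
In the setting of Proposition~\ref{prop-count}, assume that $f$ is regular, that every MME is adapted, and that $Df$ preserves an orientation of $F$. Then {\rm(T)} holds, and for every small $\chi$ there is $\delta>0$ such that
$$L(f^n)=(-1)^{\dim F}\,\#\Per_\chi(n)+O(e^{n(h-\delta)}).$$
\end{proposition}

\begin{proof}
Here $\cM$ is the set of all invariant measures with entropy $h$, so (T) follows from Lemma~\ref{lem-regular}(a). Take $\chi$ as in Section~\ref{s-count}, and let
$$Z_n=\{x:\ \max(S_na(x),S_nb(x))\ge-2\chi n\}.$$
Cover $Z_n$ by the Bowen balls of a maximal separated subset. Lemma~\ref{lem-regular}(b,c) gives $\delta_1>0$ such that, for large $n$,
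\begin{equation}\label{eq-badvolume}
\int_{Z_n}\|\Lambda Df^n\|\le e^{n(h-2\delta_1)}.
\end{equation}

\medskip\noindent\textbf{Step 1: A random perturbation.}
Let $X_1,\dots,X_J$ be smooth vector fields spanning $TM$. For small $s\in\RR^J$, put $\Phi_s(x)=\exp_x\sum s_iX_i(x)$. Set $\eta=\delta_1/d$ and $r=e^{-\eta n}$.

The equation $\Phi_s(f^nx)=x$, with $|s|<r$, defines a $C^1$ manifold of pairs $(x,s)$, of dimension $J$. The fixed points of $\Phi_s\circ f^n$ are nondegenerate when $s$ is a regular value of the projection $(x,s)\mapsto s$, hence for almost every $s$.

Cover $M$ by finitely many small sets. For $x$ in any one of them, $d$ of the coordinates of $s$ are a function, with bounded derivative, of $x$, of $f^nx$ and of the other $J-d$ coordinates. In this parametrization the projection has Jacobian at most $C\|\Lambda Df^n(x)\|$. The area formula gives
$$\int_{|s|<r}\#\big(\Fix(\Phi_s\circ f^n)\cap Z_n\big)\,ds\le Cr^{J-d}\int_{Z_n}\|\Lambda Df^n\|.$$
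By \eqref{eq-badvolume}, we can fix $s$ such that $\Phi_s\circ f^n$ has only nondegenerate fixed points, of which at most $Ce^{n(h-\delta_1)}$ lie in $Z_n$.

Let $G_n$ be the set of its fixed points outside $Z_n$. Apply Lemma~\ref{lem-shadow} with $g_{n-1}=\Phi_s\circ f$ and the other $g_j$ equal to $f$. It shows that $G_n$ is $(n,\rho)$-separated and that each of its points has index $(-1)^{\dim F}$. As $\Phi_s$ is homotopic to the identity,
$$L(f^n)=(-1)^{\dim F}\#G_n+O(e^{n(h-\delta_1)}).$$

\medskip\noindent\textbf{Step 2: Removing the perturbation.}
Take $\cN$ from Lemma~\ref{lem-tight} with $\eps=\eta/2$. Both $G_n$ and $\Per_\chi(n)$ are separated. By Lemma~\ref{lem-regular}(b), each has at most $e^{n(h-\delta_2)}$ points with empirical measure outside $\cN$, for some $\delta_2>0$.

Let $x\in G_n$ have $\delta^n_x\in\cN$. For the unperturbed map, its periodic sequence has a single jump, of size $O(e^{-\eta n})$, at a time with defect at most $\eta n/2$. So it is shadowed within $O(e^{-\eta n/2})$ by a periodic orbit of $f$. The sequence is $3\chi$-hyperbolic, so this orbit is in $\Per_\chi(n)$. In the same way, each $p\in\Per_\chi(n)$ with $\delta^n_p\in\cN$ is shadowed by a point of $G_n$. Both assignments are injective, by separation. Hence $|\#G_n-\#\Per_\chi(n)|\le e^{n(h-\delta_2)}$.
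\end{proof}

\subsection{One-dimensional center}
We now assume that $f$ satisfies the hypotheses of Theorem~\ref{thm-index}. We use the two splittings $(E^s\oplus E^c)\oplus E^u$ and $E^s\oplus(E^c\oplus E^u)$, with the maximum norm on the sums. For the first one $a=\varphi$, and for the second one $b=-\varphi$. In each case the other function is everywhere negative. For small $\chi$, the corresponding sets of periodic points are
$$\Per^\pm_\chi(n)=\{p\in\Fix(f^n):\ \pm S_n\varphi(p)\ge\chi n\}.$$

\begin{lemma}\label{lem-T}
Every MME is hyperbolic, and both splittings satisfy {\rm(T)}.
\end{lemma}

\begin{proof}
An ergodic measure with $h^u(\mu)=h$ is an MME with $h^s(\mu)<h$. By \eqref{eq-LY}, it has $\lambda^c(\mu)<0$. Again by \eqref{eq-LY}, no MME has zero center exponent.

Let $\nu_k\to\nu$, with $\nu_k$ ergodic, $\lambda^c(\nu_k)<0$ and $h(\nu_k)\to h$. Then $h^u(\nu_k)\to h$, so $h^u(\nu)=h$. Almost every ergodic component of $\nu$ has $h^u=h$, hence is an MME with negative center exponent. The other splitting is treated with $f^{-1}$.
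\end{proof}

\begin{lemma}\label{lem-neutral}
There is $\delta>0$ such that the following holds for all small $\chi$ and all $\rho'>0$. Any $(n,\rho')$-separated set of points $p\in\Fix(f^n)$ with $|S_n\varphi(p)|<\chi n$ has $O(e^{n(h-\delta)})$ elements.
\end{lemma}

\begin{proof}
The invariant measures with $h^u=h$ form a compact set, on which $\int\varphi<0$. By upper semicontinuity, there are $t,\delta>0$ such that $h^u(\mu)+t\int\varphi\,d\mu\le h-4\delta$ for every invariant $\mu$. We claim that
\begin{equation}\label{eq-pressure}
\sum_{y\in Y}e^{tS_n\varphi(y)}\le Ce^{n(h-2\delta)}
\end{equation}
for every $(n,\rho'/2)$-separated subset $Y$ of a strong unstable disc of radius $R$, with $C$ independent of the disc. Here $R$ is so small that $t\varphi$ varies by less than $\delta$ on such discs.

For one disc $W$, Section~\ref{s-unstable} gives a time $m\ge1$ and a cover of $f^mW$ by the interiors of discs $W_i$ of radius $R$ such that
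$$\sum_i\ \sup_{f^{-m}W_i}e^{tS_m\varphi}<e^{m(h-2\delta)}.$$
The same $m$ works for nearby discs, so finitely many values suffice. Iterating, we get such a cover of $f^nW$, for every $n$, with total weight at most $Ce^{n(h-2\delta)}$. Each disc of the cover contains boundedly many points of $f^nY$. This proves \eqref{eq-pressure}.

Now let $p$ be as in the statement. Moving to the time in $[0,n)$ at which $S_j\varphi(p)$ is largest, we may assume $S_j\varphi(p)\le\chi n$ for $0\le j\le n$. This costs a factor $n$ in the count.

Use a locally invariant family of plaques tangent at their centers to $E^s\oplus E^c$ \cite[Theorem 5.5]{HPS}. Let $\rho''\le\rho'/4$ be small in terms of $\chi$. By induction on time, the points of the plaque of $p$ within $\rho''e^{-2\chi n}$ of $p$ stay $\rho''$-close to its orbit for $n$ steps. Such points $y$ satisfy $S_n\varphi(y)\ge-2\chi n$. This piece of plaque meets one of $O(e^{2d\chi n})$ strong unstable discs, centered on a net chosen independently of $p$. By \eqref{eq-pressure}, the number of points $p$ is
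$$O\big(ne^{2(d+t)\chi n}e^{n(h-2\delta)}\big),$$
which suffices for small $\chi$.
\end{proof}

\begin{proposition}\label{prop-two}
For every small $\chi$,
$$L(f^n)=(-1)^{\dim E^u}\big(\#\Per^-_\chi(n)-\#\Per^+_\chi(n)\big)+O(e^{n(h-\delta)}).$$
\end{proposition}

\begin{proof}
Fix $n$. Let $g$ be so close to $f$ that each orbit in $\Fix(g^n)$ stays very close to an orbit in $\Fix(f^n)$. By the Kupka--Smale theorem, we may assume that all points of $\Fix(g^n)$ are hyperbolic. Their index is $(-1)^{\dim E^u}$ if the center is attracting, and the opposite if it is repelling.

By Lemma~\ref{lem-shadow}, each point of $\Per^\pm_\chi(n)$ has a continuation of the same index, and no other point of $\Fix(g^n)$ is $(n,\rho/2)$-close to it. Let $Z$ be the set of remaining points of $\Fix(g^n)$. They are close to points covered by Lemma~\ref{lem-neutral}. We must bound their total index.

Intersecting center-stable and center-unstable plaques \cite[Theorem 5.5]{HPS} gives locally invariant center curves. They have uniform size, are almost tangent to $E^c$, and are oriented. Since $E^s$ and $E^u$ are uniformly hyperbolic, there is $\rho'<\rho/2$, independent of $n$ and $g$, such that an orbit staying $3\rho'$-close to that of $p$ at all times lies on the center curves of that orbit.

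Call two points of $Z$ \emph{neighbors} if their orbits are at distance less than $\rho'$ at all times. Neighbors are joined by a short center arc which $g^n$ maps onto itself. The fixed points of $g^n$ on this arc are neighbors of both ends, and they are alternately attracting and repelling along it.

Match each attracting $p\in Z$ that has a neighbor above it with the nearest such neighbor $q$. Then $q$ is repelling, and $p$ is the nearest neighbor below $q$. So the matching is injective, and matched pairs have total index zero.

If two attracting points are neighbors, the lower one is matched. If two repelling points are neighbors, the upper one is matched, to the fixed point just below it. Hence the unmatched points form two sets, each containing no pair of neighbors. By Lemma~\ref{lem-neutral}, they number $O(e^{n(h-\delta)})$. Since $L(g^n)=L(f^n)$, the proposition follows.
\end{proof}

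\section{The index formula and the dichotomy}\label{s-final}

\begin{proof}[Proof of Theorem~\ref{thm-index}]
By Lemma~\ref{lem-T}, the MMEs are hyperbolic and Proposition~\ref{prop-count} applies to both splittings. So $N^\pm$ is finite and equals $\operatorname{Ab}(\#\Per_\chi^\pm(n))$. Take Abel means in Proposition~\ref{prop-two} and use \eqref{eq-abel}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-dominated}]
We first pass to an iterate for which the MMEs are adapted. The invariant measures with entropy $h$ form a compact set, and the top exponent along $E$ of each has negative average. By subadditivity and compactness, there are $\ell$ and $c>0$ such that $\int\log\|Df^\ell|E\|\,d\nu\le-c\ell$ for all of them. For every $q$,
$$\log\|Df^q|E_x\|\le\frac1\ell\sum_{0\le j<q}\log\|Df^\ell|E_{f^jx}\|+C\ell .$$
If $\mu$ is an MME of $f^q$, then $\frac1q\sum_{j<q}f^j_*\mu$ has entropy $h$ for $f$. Hence $\int\log\|Df^q|E\|\,d\mu\le-cq+C\ell$. The same argument applies to $F$. So for all large $q$, the map $f^q$ satisfies $a+b<0$ and all its MMEs are adapted.

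By Propositions~\ref{prop-count} and~\ref{prop-single} and by \eqref{eq-abel}, $f^q$ has exactly $(-1)^{\dim F}\iota(f^q)$ MMEs. This is at most the sum of the Betti numbers of $M$.

Take $q$ prime and larger than this sum. An MME of $f$ that is not ergodic for $f^q$ would give $q$ distinct MMEs of $f^q$. So $f$ and $f^q$ have the same MMEs. If $q$ is also larger than the order of every root of unity of the form $\lambda e^{-h}$, with $\lambda$ an eigenvalue of $f_*$, then $\iota(f^q)=\iota(f)$. Finally, an MME exists, so $\iota(f)\ne0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-dichotomy}]
Suppose that neither (1) nor (2) holds. The MMEs of $\hat f$ project to MMEs of $f$, so they all have nonzero center exponents of the same sign. Theorem~\ref{thm-dominated} applies to $\hat f$, with $F=E^u$ or $F=E^c\oplus E^u$. It shows that $\hat f$ has exactly $|\iota(\hat f)|\ge1$ MMEs. This proves the dichotomy when $\iota(\hat f)=0$.

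If $f$ is homotopic to the identity, then $\hat f$ is homotopic to a deck transformation, so the eigenvalues of $\hat f_*$ are roots of unity. A partially hyperbolic map has positive entropy, since strong unstable discs grow exponentially in volume \cite{HHW}. Hence $\iota(\hat f)=0$.

We return to the case where (1) and (2) fail, and let $\varrho$ be the spectral radius of $\hat f_*$. With one-dimensional center, Shub's entropy inequality holds, and entropy is upper semicontinuous jointly in the $C^1$ map and the measure \cite{LVY}. The inequality gives $\htop(g)\ge\log\varrho$ for $g$ near $f$. As $e^h$ is an eigenvalue, $h=\log\varrho$.

By semicontinuity, the MMEs of maps $g\to f$ accumulate on $f$-invariant measures with entropy $h$. So, for $g$ near $f$, their center exponents are nonzero and all have the same sign. Then $e^{\htop(g)}$ is an eigenvalue of $\hat g_*=\hat f_*$, and $\htop(g)=\log\varrho$.
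\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-torus}]
If $F$ is not orientable, pass to the double cover that orients it. This is again a torus, and the lifted map has a hyperbolic linear part with the same eigenvalues. If $F$ is orientable and $f$ reverses its orientation, pass to $f^2$. So we may assume that Theorem~\ref{thm-dominated} applies.

Among the eigenvalues of the exterior powers of $A$, the largest modulus is $e^{\htop(A)}$, and it is attained exactly once. Franks' semiconjugacy \cite{Franks} gives $h\ge\htop(A)$. Since $e^h$ is an eigenvalue, $h=\htop(A)$ and $|\iota(f)|=1$.

For the last assertion, an MME with nonpositive exponent along $E_2$ would have $h^u(\mu)=h$ by \cite{LY}. One with nonnegative exponent along $E_1$ would have $h^s(\mu)=h$. So we may take $E=E^s\oplus E_1$ and $F=E_2\oplus E^u$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-minimal}]
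As noted in \cite{BFT}, minimality allows at most one MME of each sign. Indeed, for two MMEs with negative center exponent, the dense strong unstable leaves of each cross the Pesin stable manifolds of the other transversally. So they are homoclinically related, and they coincide by \cite[Corollary 3.3]{BCS}. The positive case is symmetric.

Item (a) now follows from Theorem~\ref{thm-dichotomy}. In item (b), $N^-$ and $N^+$ belong to $\{0,1\}$ and are not both zero, and Theorem~\ref{thm-index} gives their difference.
\end{proof}

\end{document}
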